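\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{slem}{Lemma}[thm]
\newtheorem{scor}[slem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ind}[thm]{}
\newtheorem{exa}[thm]{Example}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\PP{\mathbb P}
\def\sO{\mathcal O}
\def\cA{\mathcal A}
\def\cK{\mathcal K}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Equisingularity and Simultaneous Birational Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\colon X\to B$ be a Whitney equisingular family over a complex manifold, with no restriction on the dimension, the embedding codimension or the singularities of the fibers. We prove that the canonical modification of $X$, and every relative minimal model of $X$, is flat over $B$, with normal log terminal fibers mapping bimeromorphically to those of $f$. For algebraic families, log canonical modifications commute with passage to the fibers. This last result holds for topologically trivial families of embedded hypersurfaces as well. We then relate Whitney equisingularity to simultaneous normalization, answering a question of Chiang-Hsieh and Lipman, and prove Viehweg's hyperbolicity conjecture for Whitney equisingular families with arbitrary singularities.
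\end{abstract}

\maketitle

\section*{Introduction}

Complex spaces are reduced and of pure dimension, except when they arise as fibers. Algebraic varieties are over $\C$.

\begin{defn}\label{equi}
Let $f\colon X\to B$ be a holomorphic map to a complex manifold, and let $U\subset X$ be open. We call $(f,U)$ \emph{equisingular} if one of the following holds.
\begin{itemize}
\item[(W)] $X$ has a complex analytic Whitney stratification such that $f$ is a submersion on every stratum, and $U$ is the union of the open strata.
\item[(T)] $f$ is a submersion of manifolds, $X\setminus U$ is a hypersurface, and near each of its points the pair $(X,X\setminus U)$ is topologically trivial over $B$.
\end{itemize}
In case (W) we say that $f$ is \emph{Whitney equisingular}.
\end{defn}

Chiang-Hsieh and Lipman \cite{CL} gave a numerical criterion for simultaneous normalization, and asked how that property is related to Whitney equisingularity when the fibers have dimension greater than one. Their question belongs to a larger one, going back to Teissier \cite{T1}: \emph{does equisingularity allow the singularities of all the fibers to be improved at once, by one modification of the total space?}

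We show that it does, in every dimension, for the modifications supplied by the minimal model program. The principal case of Theorem~\ref{main} is this:

\medskip
\emph{If $f\colon X\to B$ is Whitney equisingular and $Y\to X$ is the canonical modification, then $Y$ is flat over $B$, every fiber $Y_b$ is normal with log terminal singularities, and $Y_b\to (X_b)_{\rm red}$ is bimeromorphic.}
\medskip

No base change is needed. The fibers of $f$ may be nonnormal, may have nonisolated singularities, and need satisfy no Gorenstein or depth condition. Theorem~\ref{main2} and its corollary treat log canonical modifications, which restrict to the log canonical modification of each fiber.

Log terminal singularities are rational. Hence the derived direct image of the structure sheaf of a resolution of $X$ commutes with passage to the fibers, just as if there were a simultaneous resolution. For one-parameter Whitney equisingular families, the only obstruction to simultaneous normalization is then the torsion in the first direct image (Theorem~\ref{norm}). The obstruction can be nonzero, already for surfaces in $\C^3$ (Example~\ref{sextic}).

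The method has a global consequence too. The base of a projective Whitney equisingular family of general type and of maximal birational variation is of log general type (Theorem~\ref{hyp}). Popa and Schnell \cite{PS2} proved this for smooth families, and Park \cite{Pa} for Whitney equisingular families with Gorenstein rational singularities.

The background material is collected in \S1. In \S2 we take an $m$-th root of an $m$-canonical form and regard it as a section of a Hodge module. This device is due to Viehweg and Zuo \cite{VZ}, and its Hodge module form to Popa and Schnell \cite{PS1,PS2}. Park combined it with Whitney stratifications. The new step is Theorem~\ref{support}: the graded module generated by the root is supported on the conormal spaces of the strata of $X$, however bad the singularities of $X$ and of the root cover may be. This yields an inequality between discrepancies in \S3, from which the main theorems follow in \S4. The applications are in \S\S5 and~6.

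One question is not settled here. We prove that the fibers $Y_b$ above are log terminal, but not that they are canonical. If they were, each would be the canonical modification of $(X_b)_{\rm red}$.

\medskip
\centerline{*\quad*\quad*}
\smallskip

For reduced curves, the passage from Whitney equisingularity to simultaneous normalization is in \cite{T1} and \cite{BGG}. Laufer obtained simultaneous resolutions for topologically constant families of normal Gorenstein surface singularities \cite{L1}, and strong simultaneous resolutions for Whitney equisingular isolated singularities in $\C^3$ \cite{L2}. The $\mu$-constant problem for surfaces in $\C^3$ is the subject of the recent preprint \cite{OA}. In higher dimension, simultaneous resolutions are known for Newton nondegenerate $\mu$-constant families \cite{LMS}, and Varchenko proved that the log canonical threshold is constant in every $\mu$-constant family \cite{Va}. The criteria of Ishii \cite{Is} and Koll\'ar \cite[Chap.\,5]{K2} produce simultaneous canonical modifications from the constancy of plurigenera or intersection numbers. Here no such constancy is assumed.

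\section{Preliminaries.}

\begin{ind}\label{whitney}
\emph{Conormal spaces.} Let $X$ be a closed subspace of a manifold $W$, with a Whitney stratification whose strata are connected. Put
$$\Lambda=\bigcup_S T^*_SW\subset T^*W,$$
the union being over all strata. Let $S$ be a nonopen stratum, let $x\in S$, and let $\Lambda'$ be the closure of the part of $\Lambda$ over $X\setminus S$. Then $\Lambda'$ is a conic analytic set, and
\begin{equation}\label{proper}
\Lambda'_x\subsetneq (T^*_SW)_x\qquad\text{for every }x\in S.
\end{equation}
The inclusion is Whitney's condition (a). Its strictness is Teissier's theorem that nondegenerate covectors exist at every point of a stratum \cite[Chap.\,V, \S1.2]{T2}; cf.~\cite[Part I, 1.8]{GM}.
\end{ind}

\begin{ind}\label{forms}
\emph{Forms.} An \emph{$m$-form} on $X$ is a meromorphic section $\omega$ of the $m$-th power of the canonical bundle of a resolution of $X$. Components on which $\omega$ vanishes identically are disregarded. For a prime divisor $E$ on a resolution, with valuation $v_E$, put
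$$a_E(\omega)=1+\ord_E(\omega)/m .$$
The \emph{center} of $E$ is its image in $X$. For a function $g$ we have
$$a_E(g\omega^k)=a_E(\omega)+v_E(g)/mk .$$
We call $\omega$ \emph{integrable} if $a_E(\omega)>0$ for all $E$. Equivalently, $|\omega|^{2/m}$ is locally integrable on a resolution. It suffices to test the components of the divisor of $\omega$ on one log resolution.
\end{ind}

\begin{ind}\label{pairs}
\emph{Pairs.} For the terms klt, plt and lc we follow \cite{KM}. We write $a_E(Y,\Delta)$ for the \emph{log} discrepancy of a pair. If $m(K_Y+\Delta)$ is Cartier, a section $\omega$ of $\sO_Y(m(K_Y+\Delta))$ is an $m$-form, and
\begin{equation}\label{disc}
a_E(\omega)\ge a_E(Y,\Delta).
\end{equation}
Equality holds exactly when the section does not vanish identically on the center of $E$ in $Y$.

If $H$ is a reduced Cartier divisor and $(Y,\Delta+H)$ is plt, then $H$ is normal and $(H,\Delta|_H)$ is klt \cite[5.50, 5.51]{KM}. The underlying space of a klt pair has rational singularities \cite[5.22]{KM}. These facts, and the relative basepoint-free theorem, hold for complex spaces too; the vanishing theorems they need are in \cite{Na}.
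\end{ind}

\begin{ind}\label{hodge}
\emph{Hodge modules.} We use right $\mathcal D$-modules. Let $(M,F)$ underlie a finite direct sum of polarizable Hodge modules with strict supports on a manifold $W$. Index $F$ so that its lowest nonzero piece is $F_0M$. Then $\gr^FM$ is a coherent graded module over $\cA_W=\Sym T_W$. In coordinates $z_1,\dots,z_N$ we have $\cA_W=\sO_W[\xi_1,\dots,\xi_N]$, where $\xi_i$ is the symbol of $\partial_i$.

Suppose that $z_1$ vanishes identically on none of the strict supports. Let $V_\bullet M$ be the increasing Kashiwara--Malgrange filtration along $z_1=0$, indexed so that $z_1\partial_1-\alpha$ is nilpotent on $\gr^V_\alpha M$. Each $V_\alpha M$ is stable under $\sO_W$, $z_1\partial_1$, $\partial_2,\dots,\partial_N$. By \cite[3.2.1, 3.2.2]{Sa}:
\begin{itemize}
\item[(a)] $F_0M\subset V_{<0}M$.
\item[(b)] $z_1\colon F_jV_\alpha M\to F_jV_{\alpha-1}M$ is bijective for $\alpha<0$.
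\item[(c)] $\partial_1\colon F_j\gr^V_\alpha M\to F_{j+1}\gr^V_{\alpha+1}M$ is bijective for $\alpha>-1$.
\end{itemize}

Now let $Z$ be a manifold and $p\colon Z\to X\subset W$ a projective map which takes each component of $Z$ generically finitely onto a component of $X$. Let $M_Z$ be the sum of those summands of $\mathcal H^0p_+\omega_Z$ whose strict support is a component of $X$ \cite[5.3.1]{Sa}. The lowest Hodge piece of $\mathcal H^0p_+\omega_Z$ is $p_*\omega_Z$, which has no sections with nowhere dense support in $X$. So $F_0M_Z=p_*\omega_Z$. Moreover:
\begin{itemize}
\item[(d)] If $u\in p_*\omega_Z\cap V_{-1}M_Z$, then $|z_1|^{-2c}|u|^2$ is locally integrable on $Z$ for every $c<1$.
\end{itemize}
Indeed, $F$ and $V$ are jointly compatible with projective direct images \cite[3.3.17]{Sa}, and on $\omega_Z$ the $V$-filtration is given by multiplier ideals \cite[Thm.\,0.1]{BS}.
\end{ind}

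\section{Roots of pluricanonical forms.}

The aim of this section is Theorem~\ref{support}. We first record two consequences of \ref{hodge}(a)--(c).

\begin{lem}\label{V}
With $M$ and $z_1$ as in \textup{\ref{hodge}}, put $G_{<0}=\gr^FV_{<0}M\subset\gr^FM$.

{\rm(i)} $G_{<0}$ contains $F_0M$, is stable under $\sO_W[z_1\xi_1,\xi_2,\dots,\xi_N]$, and has no $z_1$-torsion.

{\rm(ii)} Let $z_1(x)=0$. Suppose that $v\in(\gr^F_jM)_x$ is killed by a homogeneous $P\in\cA_{W,x}$ with $P(dz_1(x))\ne0$. Then $v$ has a representative in $F_jV_{-1}M$.
\end{lem}

\begin{proof}
(i) Only the last assertion needs proof. Let $w\in F_jV_{<0}M$ with $wz_1\in F_{j-1}M$. By (b), $wz_1=w'z_1$ for some $w'\in F_{j-1}V_{<0}M$. By (b) again, $w=w'$.

(ii) Suppose not. Choose a representative $w\in F_jV_\alpha M$ with $\alpha>-1$ minimal. Its class in $\gr^F_j\gr^V_\alpha M$ is nonzero. Let $k=\deg P$. By (c), the class of $w\partial_1^k$ in $\gr^F_{j+k}\gr^V_{\alpha+k}M$ is nonzero.

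On the other hand, the coefficient of $\xi_1^k$ in $P$ is a unit. So $Pv=0$ gives
$$w\partial_1^k\in F_{j+k-1}M+V_{\alpha+k-1}M,$$
and that class is zero, a contradiction.
\end{proof}

\begin{ind}\label{root}
Let $\omega$ be an integrable $m$-form on $X\subset W$. Locally on $X$, resolving a cyclic cover of a resolution gives a map $p\colon Z\to X$ as in \ref{hodge} and a meromorphic form $u$ of top degree on $Z$ with $u^m=p^*\omega$. Since $|u|^2$ is locally integrable, $u$ is holomorphic. Thus $u\in F_0M_Z$. We call any such $u$ a \emph{root} of $\omega$, and put
$$\Ch(u)=\operatorname{Supp}(\cA_W\cdot u)\subset T^*W,\qquad\text{where }\cA_W\cdot u\subset\gr^FM_Z .$$
This is the zero set of the annihilator of $u$, a homogeneous ideal. It lies over $X$.
\end{ind}

The next lemma is the local form of the observation of Viehweg and Zuo. It says that the zeros of $\omega$ contribute nothing to $\Ch(u)$.

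\begin{slem}\label{smooth}
Over an open set on which $X$ is smooth and $\omega$ is holomorphic, $\Ch(u)\subset T^*_XW$.
\end{slem}

\begin{proof}
Take coordinates with $X=\{z_{n+1}=\dots=z_N=0\}$, and put $dz=dz_1\wedge\dots\wedge dz_n$. Write $u=s\,p^*dz$. The meromorphic function $s$ is holomorphic, because $s^m$ is.

Let $i\le n$. Over the dense open subset of $X$ where $p$ is \'etale, $\partial_i$ acts on $p_*\omega_Z$ as minus the Lie derivative. So there
$$u\,\partial_i=-d\bigl(s\,p^*(\iota_{\partial_i}dz)\bigr).$$
The right side is a holomorphic form on $Z$, hence a section of $F_0M_Z$. As $M_Z$ has no sections with nowhere dense support in $X$, the equality holds everywhere. Thus $\xi_iu=0$ in $\gr^FM_Z$ for all $i\le n$.
\end{proof}

\begin{slem}\label{extend}
Suppose that $z_1$ vanishes identically on no component of $X$. If a homogeneous $P\in\sO_W[\xi_2,\dots,\xi_N]$ vanishes on the part of $\Ch(u)$ where $z_1\ne0$, then it vanishes on $\Ch(u)$.
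\end{slem}

\begin{proof}
The function $z_1P$ vanishes on $\Ch(u)$. So locally $z_1^kP^ku=0$ for some $k$. By \ref{V}(i), $P^ku$ lies in $G_{<0}$, which has no $z_1$-torsion. Hence $P^ku=0$.
\end{proof}

\begin{thm}\label{support}
Let $X\subset W$ be Whitney stratified, let $U$ be the union of the open strata, and let $\Lambda$ be as in \textup{\ref{whitney}}.

{\rm(i)} If $u$ is a root of an integrable form which is holomorphic on $U$, then $\Ch(u)\subset\Lambda$.

{\rm(ii)} Let $x$ be a point of a nonopen stratum $S$. There is a function $l$ near $x$, vanishing on $S$ but on no component of $X$, with the following property. If $u$ is a root of an integrable form defined near $x$ and holomorphic on $U\cap\{l\ne0\}$, then $\Ch(u)_x\subset(T^*_SW)_x$.
\end{thm}

\begin{proof}
We use descending induction on the dimension of the stratum. Over $U$, (i) is Lemma~\ref{smooth}. At a point of a nonopen stratum $S$, (ii) implies (i). So it suffices to prove (ii) at $x\in S$, assuming (i) over all strata of larger dimension. Near $x$ these strata cover $X\setminus S$.

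By \eqref{proper} there is a function $l$ on $W$ vanishing on $S$ with $dl(x)\notin\Lambda'_x$. Since $\Lambda'$ is closed, $l$ vanishes on no component of $X$ near $x$. Take coordinates with $z_1=l$. The inductive hypothesis gives
\begin{equation}\label{off}
\Ch(u)\cap\{l\ne0\}\subset\Lambda'.
\end{equation}

Let $\sigma\colon T^*W\to W\times\C^{N-1}$ be the projection that forgets $\xi_1$. Since $dl(x)\notin\Lambda'_x$, after shrinking $W$ we have
$$|\xi_1|\le \text{const}\cdot|(\xi_2,\dots,\xi_N)|\quad\text{on }\Lambda'.$$
So $\sigma$ is proper on $\Lambda'$, and $\sigma(\Lambda')$ is a closed conic analytic set.

Let $\eta\in T^*_xW$ lie outside $(T^*_SW)_x$. That linear space contains both $\Lambda'_x$ and $dl(x)$, so $\sigma(\eta)\notin\sigma(\Lambda')$. Hence, near $x$, some homogeneous $P\in\sO_W[\xi_2,\dots,\xi_N]$ vanishes on $\Lambda'$ but not at $\eta$. By \eqref{off} and Lemma~\ref{extend}, $P$ vanishes on $\Ch(u)$. Thus $\eta\notin\Ch(u)$.
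\end{proof}

\section{An inequality for discrepancies.}

In this section $(f,U)$ is equisingular, and $t$ is a function on $B$ with nowhere vanishing differential. We write $t$ also for $t\circ f$.

\begin{prop}\label{local}
Let $x\in X\setminus U$ with $t(x)=0$. There is a function $l$ near $x$, vanishing on no component of $X$, with the following properties.

{\rm(i)} In case \textup{(W)}, $l$ vanishes on the stratum of $x$. In case \textup{(T)}, $l$ vanishes on $X\setminus U$.

{\rm(ii)} If $\omega$ is an integrable $m$-form near $x$, holomorphic on $U\cap\{l\ne0\}$, then $a_E(\omega)\ge v_E(t)$ for every $E$ whose center contains $x$.
\end{prop}

\begin{proof}
We first choose $l$, and an embedding $X\subset W$ in which $t$ is a coordinate, so that every root $u$ of every $\omega$ as in (ii) satisfies
\begin{equation}\label{nonchar}
dt(x)\notin\Ch(u).
\end{equation}

In case (W), embed $X$ over $B$ in $W=W'\times B$, and take $l$ from \ref{support}(ii). As $t$ is a submersion on the stratum of $x$, \eqref{nonchar} holds.

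In case (T), let $l$ be an equation of $X\setminus U$, and let $j\colon U\to X$ be the inclusion. Let $\Gamma\subset T^*X$ be the closure of $\{\lambda\,dl(y)\mid y\in U,\ \lambda\in\C\}$, a conic analytic set. We use two known facts. The microsupport of $Rj_*\C$ contains $\Gamma_x$ \cite[\S3]{Gi}. And $dt(x)$ lies in the microsupport of a constructible complex only if $x$ lies in the closed support of its vanishing cycles along $t$ \cite[\S3]{Ma}. By topological triviality, these vanishing cycles are zero near $x$ for $Rj_*\C$. So $dt(x)\notin\Gamma$.

Choose a homogeneous $P\in\cA_X$ vanishing on $\Gamma$ but not at $dt(x)$. Embed $X$ in $W=\C\times X$ as the graph $z_1=l$. Then $P$ does not involve $\xi_1$, and by Lemma~\ref{smooth} it vanishes on $\Ch(u)$ where $z_1\ne0$. Lemma~\ref{extend} gives \eqref{nonchar}.

In both cases, now apply \ref{V}(ii) to the $V$-filtration along $t=0$. It gives $u\in V_{-1}M_Z$ near $x$. By \ref{hodge}(d), $|t|^{-2c}|\omega|^{2/m}$ is integrable over a neighborhood of $x$ for every $c<1$. Hence $a_E(\omega)>c\,v_E(t)$ for every $c<1$.
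\end{proof}

The poles allowed along $l=0$ let us make the inequality strict.

\begin{thm}\label{ineq}
Let $\omega$ be an integrable $m$-form on $X$ which is holomorphic on $U$. Then
$$a_E(\omega)>v_E(t)$$
for every divisor $E$ whose center lies in $X\setminus U$.
\end{thm}

\begin{proof}
We may assume that $v_E(t)>0$. Let $x$ be a general point of the center of $E$, and take $l$ from Proposition~\ref{local}. In case (W) the center lies, near $x$, in the stratum of $x$. So in either case $v_E(l)>0$.

For large $k$ the form $\omega^k/l$ is integrable near $x$, since only finitely many divisors have to be tested. It is holomorphic on $U\cap\{l\ne0\}$. Hence
$$a_E(\omega)-v_E(l)/mk\ge v_E(t).\qedhere$$
\end{proof}

\section{Main Theorems.}

By a \emph{model} of $(X,U)$ we mean a locally projective bimeromorphic map $\pi\colon Y\to X$ together with an effective $\Q$-divisor $\Delta$ on $Y$, such that:
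\begin{itemize}
\item $Y$ is normal and $\pi$ is an isomorphism over $U$;
\item $\Delta$ is supported outside $\pi^{-1}U$;
\item $K_Y+\Delta$ is $\Q$-Cartier and $\pi$-semiample.
\end{itemize}

The basic example is the \emph{canonical modification}: here $\Delta=0$, $Y$ has canonical singularities, and $K_Y$ is $\pi$-ample. It exists by \cite{BCHM} for algebraic $X$, and by \cite{DHP} for complex spaces. Any minimal model over $X$ of a resolution of $X$ is another example with $\Delta=0$. Indeed, it is an isomorphism over the smooth locus by the negativity lemma, and $K_Y$ is $\pi$-semiample by the basepoint-free theorem.

\begin{thm}\label{main}
Let $(f,U)$ be equisingular, and let $(Y,\Delta)$ be a klt model of $(X,U)$. Then $Y$ is flat over $B$, and for every $b\in B$:

{\rm(i)} the fiber $Y_b$ is normal, and $Y_b\to (X_b)_{\rm red}$ is bimeromorphic;

{\rm(ii)} the pair $(Y_b,\Delta|_{Y_b})$ is klt, and is a model of $((X_b)_{\rm red},U_b)$.
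\end{thm}

\begin{proof}
The assertions are local on $X$. Let $t_1,\dots,t_d$ be coordinates centered at $b$. Put $t=t_1$ and $H=\{t=0\}$, and denote inverse images of $H$ by a subscript.

For suitable $m$, the sheaf $\sO_Y(m(K_Y+\Delta))$ is invertible and generated by global sections. These sections are holomorphic on $U$, and by \eqref{disc} they are integrable. For any given $E$, one of them gives equality in \eqref{disc}. So Theorem~\ref{ineq} yields
\begin{equation}\label{plt}
a_E(Y,\Delta)>v_E(t)\qquad\text{whenever $E$ lies over }X\setminus U .
\end{equation}

A component $E$ of $Y_H$ has $a_E(Y,\Delta)\le1\le v_E(t)$. So no component of $Y_H$ lies over $X\setminus U$, and $U_H$ is dense in $Y_H$. Since $t$ is a submersion on $U$ and $Y$ is normal, $Y_H$ is reduced.

The log discrepancy of $E$ for $(Y,\Delta+Y_H)$ is $a_E(Y,\Delta)-v_E(t)$. By \eqref{plt}, and because $U_H$ is smooth, this pair is plt. Hence $Y_H$ is normal and $(Y_H,\Delta|_{Y_H})$ is klt, see \ref{pairs}.

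The map $(X_H)_{\rm red}\to H$, with the open set $U_H$, is again equisingular. In case (W) this is because transversal sections of Whitney stratifications are Whitney stratifications; in case (T) it is immediate. By adjunction, $(Y_H,\Delta|_{Y_H})$ is a klt model of $((X_H)_{\rm red},U_H)$. Induction on $d$ now proves (i) and (ii). It also shows that $t_1,\dots,t_d$ is a regular sequence in $\sO_Y$ along $Y_b$, which gives flatness.
\end{proof}

There is a consequence in which no family appears.

\begin{scor}
Let $X$ be Whitney stratified, and let $Y$ be its canonical modification or a relative minimal model. Then every exceptional prime divisor on $Y$ maps onto the closure of a stratum.
\end{scor}

\begin{proof}
Let $C$ be the image of such a divisor $E$, let $x\in C$ be general, and let $S$ be the stratum of $x$. Suppose that $\dim C<\dim S$. Choose a function $t$ near $x$ which vanishes on $C$ and is a submersion on $S$. By condition (a), $t$ is Whitney equisingular near $x$. But $E$ lies in the fiber $t=0$ of $Y$, contrary to \ref{main}(i).
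\end{proof}

\begin{thm}\label{main2}
Let $(f,U)$ be equisingular, and let $(Y,\Delta)$ be an lc model of $(X,U)$ with $K_Y+\Delta$ $\pi$-ample. Assume that all the data are algebraic. Then the conclusions of Theorem~\textup{\ref{main}} hold, with lc in place of klt.
\end{thm}

\begin{proof}
Assume that $X$ is affine, and let $t$ and $H$ be as before. By the same induction, it suffices to show that $(Y,\Delta+Y_H)$ is lc, that $U_H$ is dense in $Y_H$, and that $Y_H$ is normal.

Let $g$ be a function vanishing on $X\setminus U$ but on no component of $X$. If $\omega$ is a section of $\sO_Y(m(K_Y+\Delta))$, then $g\omega^k$ is integrable for every $k$. Apply Theorem~\ref{ineq} to it and let $k\to\infty$. We get $a_E(Y,\Delta)\ge v_E(t)$ for all $E$ over $X\setminus U$. So $(Y,\Delta+Y_H)$ is lc. In particular $Y_H$ is reduced, and it contains no lc center of $(Y,\Delta)$.

Let $Q$ be the union of these lc centers. It contains no component of $Y_H$. Suppose that $E$ lies over $X\setminus U$ and that its center in $Y$ is not contained in $Q$. By ampleness, some section of some $\sO_Y(m(K_Y+\Delta))$ vanishes on $Q$ but not on that center. Such a section is integrable, so \eqref{plt} holds for $E$. As in the preceding proof, $U_H$ is therefore dense in $Y_H$, and $Y_H$ is normal outside $Q$.

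Let $\zeta\in Q$ be a point of codimension one in $Y_H$. An lc center through $\zeta$ is not contained in $Y_H$, so it is a component of $\lfloor\Delta\rfloor$. On an lc surface the reduced part of the boundary has at worst nodes \cite[2.31]{K1}. Hence $Y_H$ is regular at $\zeta$. Finally, $Y_H$ satisfies $(S_2)$, because it is Cartier and $(Y,\Delta+Y_H)$ is lc; see \cite{Al} or \cite[2.3]{K2}. So $Y_H$ is normal.
\end{proof}

Let $X$ be a normal variety and $D$ a $\Q$-divisor with coefficients in $[0,1]$. A \emph{log canonical modification} of $(X,D)$ is a projective birational map $\pi\colon Y\to X$ such that $(Y,\Delta)$ is lc and $K_Y+\Delta$ is $\pi$-ample, where $\Delta$ is the strict transform of $D$ plus the reduced exceptional divisor. If $K_X+D$ is $\Q$-Cartier, it exists and is unique, it is an isomorphism over the lc locus, and its exceptional locus has pure codimension one \cite[Thm.\,1.1, Lemma 2.4]{OX}.

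\begin{scor}
Let $(f,U)$ be algebraic and equisingular, with $X$ normal. Let $D$ be as above, supported outside $U$, with $K_X+D$ $\Q$-Cartier. Then the log canonical modification $(Y,\Delta)$ of $(X,D)$ is flat over $B$. Each $(Y_b,\Delta|_{Y_b})$ is the log canonical modification of the normalization of $(X_b)_{\rm red}$, with the image of $\Delta|_{Y_b}$ as boundary.
\end{scor}

\begin{proof}
In view of \ref{main2}, we need only see that an exceptional prime divisor $E\subset Y_b$ has coefficient one in $\Delta|_{Y_b}$. Since $Y_b$ is normal and $Y$ is flat over $B$, $Y$ is smooth at the generic point of $E$. That point lies on a $\pi$-exceptional divisor, so the coefficient is at least one. It is at most one because the fiber is lc.
\end{proof}

In case (T) the corollary applies with $D$ equal to the hypersurface $X\setminus U$, whatever the dimension of its singular locus.

\section{Application to simultaneous normalization.}

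Let $\rho\colon\widetilde X\to X$ and $\rho_b\colon\widetilde{X_b}\to (X_b)_{\rm red}$ be resolutions, and let $\overline X$ be the normalization of $X$. Suppose that $f$ is flat with reduced fibers. By \cite[Prop.\,5.4]{CL}, it is \emph{equinormalizable}, that is, it admits a simultaneous normalization, if and only if the fibers of $\overline X\to B$ are normal.

\begin{thm}\label{norm}
Let $f\colon X\to B$ be Whitney equisingular. Then for every $b\in B$,
$$R\rho_*\sO_{\widetilde X}\otimes^{L}_{\sO_B}\C_b\cong R\rho_{b*}\sO_{\widetilde{X_b}}\,.$$
If moreover $f$ is flat with reduced fibers, then:

{\rm(i)} If $R^1\rho_{b*}\sO_{\widetilde{X_b}}=0$ for all $b$, then $f$ is equinormalizable.

{\rm(ii)} If $\dim B=1$, then $f$ is equinormalizable if and only if $R^1\rho_*\sO_{\widetilde X}$ is flat over $B$.
\end{thm}

\begin{proof}
Let $\pi\colon Y\to X$ be the canonical modification. By \ref{main}, $Y$ and $Y_b$ have rational singularities, so the two derived direct images are $R\pi_*\sO_Y$ and $R\pi_*\sO_{Y_b}$. The displayed isomorphism follows from the flatness of $Y$.

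With coordinates $t_1,\dots,t_d$ centered at $b$, put $Y^j=\{t_1=\dots=t_j=0\}\subset Y$ and $\mathcal R^j=R^1\pi_*\sO_{Y^j}$. There are exact sequences
$$0\to\pi_*\sO_{Y^j}\big/t_{j+1}\pi_*\sO_{Y^j}\to\pi_*\sO_{Y^{j+1}}\to\mathcal R^j\xrightarrow{\,t_{j+1}\,}\mathcal R^j\to\mathcal R^{j+1}.$$
Here $\pi_*\sO_{Y^0}$ and $\pi_*\sO_{Y^d}$ are the integral closures of $\sO_X$ and $\sO_{X_b}$.

In (i) we have $\mathcal R^d=0$. By Nakayama's lemma and descending induction, every $\mathcal R^j$ vanishes along $X_b$. So $\pi_*\sO_Y\otimes_{\sO_B}\C_b=\pi_*\sO_{Y_b}$, and the fiber of $\overline X$ over $b$ is normal.

When $d=1$, the sequence shows that this fiber is normal exactly when $t_1$ is injective on $\mathcal R^0$. This gives (ii).
\end{proof}

The hypothesis of (i) holds whenever the normalized fibers have rational singularities. For curves it is automatic, which explains the classical case. For surfaces it cannot be dropped. The next example should be compared with one of Wahl's, reported in the Introduction of \cite{CL}.

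\begin{exa}\label{sextic}
\emph{A Whitney equisingular family of reduced surfaces in $\C^3$ which is not equinormalizable.}

Let $C$ be a nonhyperelliptic curve of genus $4$. A general hyperplane $\Sigma\subset H^0(K_C)$ gives a birational immersion of $C$ onto a plane sextic with six nodes. By Serre duality, $\Sigma$ is the kernel of cup product with some $v\in H^1(\sO_C)$. Put $L_t=K_C\otimes\exp(tv)$ for $t$ in a small disc $B$.

The cohomology of the bundles $L_t$ is computed by a map $\sO_B^4\to\sO_B$ which vanishes at $t=0$ and has derivative $v$ there. Its kernel is a subbundle of rank three, with fibers $\Sigma_0=\Sigma$ and $\Sigma_t=H^0(L_t)$ for $t\ne0$. For small $t$, $\Sigma_t$ still maps $C$ birationally onto a sextic with six nodes. Let $X\subset\C^3\times B$ be the family of cones over these sextics. It is flat with reduced fibers.

Stratify $X$ by the axis $0\times B$, the punctured cones over the nodes, and the rest. Away from the axis the family is locally an analytic product. The line from $(0,t)$ to $(z,t)$ is tangent to the stratum of $(z,t)$. By homogeneity, that stratum also has a tangent vector $\partial_t+w$ with $w\in\C^3$ and $|w|\le\text{const}\cdot|z|$. These two facts give Whitney's conditions along the axis.

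The total spaces of the $L_t^{-1}$ resolve $X$ and its fibers. So the homogeneous elements of degree one in the integral closure of $\sO_{X_0}$ form the four-dimensional space $H^0(K_C)$, while those that lift to the integral closure of $\sO_X$ form its subspace $\Sigma$. Hence the family is not equinormalizable.
\end{exa}

\section{Application to projective families.}

Here variation is meant in Viehweg's birational sense. A smooth quasi-projective variety $B$ is \emph{of log general type} if $K_{\overline B}+D$ is big, where $\overline B$ is a smooth projective compactification with simple normal crossing boundary $D$.

\begin{thm}\label{hyp}
Let $f\colon X\to B$ be a projective Whitney equisingular morphism of irreducible varieties, with $B$ smooth and quasi-projective. Assume that the geometric generic fiber is irreducible and that its resolutions are of general type or, more generally, have a good minimal model. If $f$ has maximal variation, then $B$ is of log general type.
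\end{thm}

\begin{proof}
We follow the plan of \cite{PS2}, with Theorem~\ref{support} taking the place of smoothness. Assume that $\dim B>0$. Choose a line bundle $A$ on $\overline B$ with $A(-D)$ ample, and put $L=\omega_{\overline B}\otimes A$.

\emph{Step 1: a root.} The reduced fiber powers of $X$ over $B$ are again irreducible and Whitney equisingular. Indeed, the product stratification is transversal to the diagonal, and the fiber power of $U$ is dense and smooth over $B$.

We use the following consequence of the theorems of Viehweg, Koll\'ar and Kawamata, which constitutes steps (1) and (2) of the proof in \cite{PS2}. After $X$ is replaced by a suitable fiber power, there are a smooth projective model $\bar f\colon\widetilde X\to\overline B$, an open set $B^\circ\subset\overline B$ with complement of codimension at least two, and a nonzero section $\omega$ over $B^\circ$ of some power $(\omega_{\widetilde X}\otimes\bar f^*L^{-1})^{\otimes m}$.

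We may assume that $\widetilde X$ maps to $X$ over $B$. Locally on $B\cap B^\circ$, once $L$ is trivialized, $\omega$ is an integrable $m$-form on $X$ which is holomorphic on $U$. Choose a generically finite $Z\to\widetilde X$, with $Z$ smooth and projective, on which $\omega$ has an $m$-th root $u$. Let $h\colon Z\to\overline B$ be the resulting map, and let $N$ be the summand of $\mathcal H^0h_+\omega_Z$ with strict support $\overline B$. Then $F_0N=h_*\omega_Z$, because the latter is torsion-free. Over $B^\circ$, $u$ gives an inclusion $L\subset F_0N$. Put
$$G=\bigoplus_jG_j=\cA_{\overline B}\cdot L\subset\gr^FN .$$

\emph{Step 2: locally on $B\cap B^\circ$, $G_j=0$ for large $j$.} Embed $X$ in $W=\PP^r\times B$, with projection $q\colon W\to B$. The module $\mathcal H^0q_+M_Z$ is a direct summand of $\mathcal H^0h_+\omega_Z$, and it contains $u$. By strictness of direct images \cite[5.3.1]{Sa},
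$$\gr^F\mathcal H^0q_+M_Z=R^0q_*\bigl(\gr^FM_Z\otimes^L_{\cA_W}q^*\cA_B\bigr).$$
The element $u$ lies in the image of the coherent $\cA_B$-module
$$R^0q_*\bigl(\cA_Wu\otimes^L_{\cA_W}q^*\cA_B\bigr).$$
A covector $\eta$ on $B$ lies in the support of this module only if $q^*\eta\in\Ch(u)$ at some point of the fiber. By \ref{support}(i), $q^*\eta$ is then conormal to a stratum, and so $\eta=0$. Thus a power of the ideal of the zero section kills $u$, as claimed.

\emph{Step 3: the last piece of $G$.} Let $k$ be the largest integer for which $G_k$ is generically nonzero, and put
$$\cK=\ker\bigl(\gr^F_kN\to\gr^F_{k+1}N\otimes\Omega^1_{\overline B}\bigr).$$
Let $G'_j\subset G_j$ be the image of $\Sym^jT_{\overline B}(-\log D)\otimes L$. We claim that $G'_k(-D)$ maps into $\cK$ outside a set of codimension two. It is enough to check this near a general point of a prime divisor $\{t=0\}$, where $G_{k+1}$ is killed by a power of $t$. We use the $V$-filtration along that divisor.

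If the divisor meets $B$, then by Step 2 and \ref{V}(ii) we have $G\subset\gr^FV_{<0}N$. This sheaf has no $t$-torsion, so $G_{k+1}=0$ and $G_k\subset\cK$.

If the divisor lies in $D$, then $G'_{k+1}\subset\gr^FV_{<0}N$ by \ref{V}(i), so $G'_{k+1}=0$. Since $tT_{\overline B}\subset T_{\overline B}(-\log D)$, it follows that $tG'_k\subset\cK$. This proves the claim.

\emph{Step 4: positivity.} Dualizing and extending across codimension two, we get a nonzero map
$$(\cK\otimes\omega_{\overline B}^{-1})^\vee\otimes A(-D)\longrightarrow\Omega^1_{\overline B}(\log D)^{\otimes k}.$$
By the theorem of Popa and Wu \cite[Thm.\,A]{PW}, the dual of a Kodaira--Spencer kernel of a polarizable Hodge module with strict support $\overline B$ is weakly positive. In terms of right modules this dual is $(\cK\otimes\omega_{\overline B}^{-1})^\vee$. Since $A(-D)$ is ample, the image of the map has big determinant. This forces $k>0$, and shows that a positive tensor power of $\Omega^1_{\overline B}(\log D)$ contains a big line bundle. By the theorem of Campana and P\u aun \cite[Thm.\,7.11]{CP}, $K_{\overline B}+D$ is then big.
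\end{proof}

\end{document}
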